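\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\m}{{\mathfrak{m}}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\ann}{\operatorname{ann}}
\newcommand{\gr}{\operatorname{gr}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{Commuting matrices generate algebras of linear size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that $d$ commuting $n\times n$ matrices generate an algebra of dimension less than
$c_dn$, for an explicit constant $c_d$ which is best possible up to a factor of two. For three
matrices the dimension is less than $2n$.
\end{abstract}


\maketitle

How fast can the dimension of the unital algebra generated by $d$ commuting $n\times n$ matrices
grow with $n$, when $d$ is fixed? In this note we show that the growth is linear, and we
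determine the constant to within a factor of two for every $d$.

For $d=2$ the dimension is at most $n$, by a theorem of Gerstenhaber \cite{Ge}. This fails for
$d=4$, and whether it holds for $d=3$ is a long-standing problem \cite{HO}. It is known for
$n\le 10$ in characteristic zero \cite{Si} and for special classes of triples, such as those in
\cite{RS}. However, the variety of commuting triples is reducible for large $n$ \cite{Gur}, so
one cannot reduce to diagonal matrices. Schur's bound $\lfloor n^2/4\rfloor+1$ holds for any
number of matrices \cite{Sc}. We know of no bound linear in $n$ in the literature for any
$d\ge 3$. For $d=3$ we obtain $2n-1$; we do not decide whether $n$ is a bound.

As in Bergman's study of these questions \cite{Be}, we treat the problem as one of comparing
the length of an Artinian ring with the length of a faithful module. Rings are commutative,
modules called $M$ are finitely generated, and $\lambda$ denotes length. The closest earlier
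result is due to Cowsik \cite{C}, who proved it for algebras of matrices in connection with
Schur's bound. We give a proof in the form that we will later refine.

\begin{prop}[Cowsik]\label{cowsik}
Let $R$ be an Artinian local ring and $M$ a faithful $R$-module. Then $R$ has an ideal $J$ such
that $J^2=0$ and $\lambda(R/J)\le\lambda(M)$.
\end{prop}

\begin{proof}
Consider the ideals for which $\lambda(R/J)+\lambda(JM)$ is as small as possible, and let $J$ be
minimal among them. Comparison with the unit ideal gives $\lambda(R/J)\le\lambda(M)$. Let $E$ be
the injective hull of the residue field, let $\ell\in\Hom_R(M,E)$, and put
$J'=\{a\in J\mid \ell(aJM)=0\}$. Sending $a$ to the map $u\mapsto\ell(au)$ embeds $J/J'$ in
$\Hom_R(JM/J'M,E)$. Thus $\lambda(J/J')\le\lambda(JM/J'M)$, so that $J'$ also attains the
minimum, and $J'=J$. Every $\ell$ therefore vanishes on $J^2M$. Hence $J^2M=0$, and $J^2=0$.
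\end{proof}

Our plan resembles Huneke's proof \cite{Hu} that an ideal $I$ of height at least two in an
unramified regular local ring $S$ is not a product $JK$ of proper ideals if $S/I$ is Gorenstein.
After passing to the Artinian case, he makes an extremal choice of the two factors, and duality
then gives what amounts to the equality $\lambda(S/JK)=\lambda(S/J)+\lambda(S/K)$. On the other
hand, the difference of the two sides is the partial Euler characteristic
$\sum_{i\ge2}(-1)^i\lambda(\Tor_i^S(S/J,S/K))$, and he shows that this is not zero. We too choose
pairs of ideals extremally, apply duality, and compare the outcome with the colength of the
product. A faithful module will provide a one-parameter family of such pairs. The estimate we
need for the product goes in the direction opposite to Huneke's, and is inequality
\eqref{product} below. It is a version for colengths of the Minkowski inequality for
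multiplicities of Teissier and Rees--Sharp \cite{ReS}, and of the Brunn--Minkowski inequality for
coconvex bodies \cite{KT}. The use of a slope parameter is modeled on Harder--Narasimhan
filtrations.

For $d\ge2$ put
$$c_d=\frac{\Gamma(d)}{\Gamma\bigl(\frac{d+1}{2}\bigr)^2}.$$
For odd $d$ this is the middle binomial coefficient $\binom{d-1}{(d-1)/2}$. Thus $c_3=2$,
$c_4=32/(3\pi)$ and $c_5=6$, and $c_d$ is asymptotic to $2^d/\sqrt{2\pi d}$. We can now state the
main theorem.

\begin{thm}\label{main}
Let $(R,\m)$ be an Artinian local ring whose maximal ideal can be generated by $d\ge2$ elements,
and let $M$ be a faithful $R$-module. Then
$$\lambda(R)<c_d\,\lambda(M).$$
\end{thm}

\begin{proof}
Write $n=\lambda(M)$. For a real number $t>0$ let
$$\varphi(t)=\min_J\ \bigl\{\lambda(R/J)+t\,\lambda(JM)\bigr\},$$
where $J$ runs over all ideals of $R$, including $0$ and $R$. We call $J$ \emph{$t$-extremal} if
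it attains this minimum.

We first show that
\begin{equation}\label{zero}
JK=0\quad\text{if $J$ is $s$-extremal, $K$ is $t$-extremal, and $st>1$.}
\end{equation}
Let $E$ be the injective hull of $k=R/\m$, fix $\ell\in\Hom_R(M,E)$, and consider the ideals
$$J'=\{a\in J\mid \ell(aKM)=0\},\qquad K'=\{b\in K\mid \ell(bJM)=0\}.$$
For $b\in K$, the map $JM\to E$ given by $u\mapsto\ell(bu)$ vanishes on $J'M$, and it is the zero
map exactly when $b\in K'$. So $K/K'$ embeds in $\Hom_R(JM/J'M,E)$, and Matlis duality gives
$$\lambda(K/K')\le\lambda(JM/J'M).$$
Since $J$ is $s$-extremal, comparison of $J$ with $J'$ gives
$s\,\lambda(JM/J'M)\le\lambda(J/J')$. Combining these, and then exchanging the roles of $J$ and
$K$, we find
$$s\,\lambda(K/K')\le\lambda(J/J'),\qquad t\,\lambda(J/J')\le\lambda(K/K').$$
As $st>1$, both lengths are zero. Thus $J'=J$, which says that $\ell(JKM)=0$. This holds for
every $\ell$, so $JKM=0$, and \eqref{zero} follows because $M$ is faithful.

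Next we recover $n$ from the colengths of the extremal ideals. Only finitely many pairs
$(\lambda(R/J),\lambda(JM))$ occur, so $\varphi$ is the minimum of finitely many affine functions.
It is continuous and piecewise affine, with finitely many corners. If $t$ is not a corner, choose
a $t$-extremal ideal $J_t$. The affine function attached to $J_t$ agrees with $\varphi$ near $t$.
Hence $J_t$ is $s$-extremal for all $s$ close to $t$, and
$$f(t)=\lambda(R/J_t)$$
is constant on each interval containing no corner. For $t<1/n$ we have $J_t=R$ and
$\varphi(t)=tn$. For $t>\lambda(R)$ we have $J_t=0$ and $\varphi(t)=\lambda(R)$, because $JM\ne0$
whenever $J\ne0$. The continuous function $\varphi(t)/t$ therefore equals $n$ near zero and tends
to $0$ at infinity. Away from the corners it equals $f(t)/t+\lambda(J_tM)$, and its derivative is
$-f(t)/t^2$. It follows that
\begin{equation}\label{integral}
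n=\int_0^\infty\frac{f(t)}{t^2}\,dt=\int_0^\infty f(1/t)\,dt.
\end{equation}
Moreover, if neither $t$ nor $1/t$ is a corner, we may apply \eqref{zero} with $s$ slightly
larger than $t$ to obtain
\begin{equation}\label{pair}
J_t\,J_{1/t}=0.
\end{equation}

So far the number of generators of $\m$ has played no role. It enters through the following
claim: if $J$ and $K$ are ideals of $R$ with $JK=0$, then
\begin{equation}\label{product}
\lambda(R)\le\frac{\lambda(R/J)}{\theta^{d-1}}+\frac{\lambda(R/K)}{(1-\theta)^{d-1}}
\qquad\text{for all }0<\theta<1.
\end{equation}
To prove it, write $\gr_{\m}R=P/I$ with $P=k[x_1,\dots,x_d]$. The ideals of leading forms of $J$
and $K$ have the same colengths as $J$ and $K$, and their product in $\gr_{\m}R$ is zero. Take
their preimages in $P$, and let $\mathfrak a$ and $\mathfrak b$ be the initial ideals of these
preimages for some monomial order. Then $\lambda(P/\mathfrak a)=\lambda(R/J)$ and
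$\lambda(P/\mathfrak b)=\lambda(R/K)$. The product $\mathfrak a\mathfrak b$ lies in the initial
ideal of $I$, so $\lambda(R)\le\lambda(P/\mathfrak a\mathfrak b)$.

For a monomial ideal $\mathfrak c$ of finite colength, let $N(\mathfrak c)$ be the union of the
orthants $\alpha+\mathbb R_{\ge0}^d$ over all monomials $x^\alpha\in\mathfrak c$. Its complement
in $\mathbb R_{\ge0}^d$ is a disjoint union of $\lambda(P/\mathfrak c)$ half-open unit cubes.
Consequently the function
$$h_{\mathfrak c}(y)=\min\{z\ge0\mid (y,z)\in N(\mathfrak c)\},\qquad
y\in\mathbb R_{\ge0}^{d-1},$$
has integral $\lambda(P/\mathfrak c)$. Since
$N(\mathfrak a)+N(\mathfrak b)\subseteq N(\mathfrak a\mathfrak b)$, we have
$$h_{\mathfrak a\mathfrak b}(y)\le h_{\mathfrak a}(\theta y)+h_{\mathfrak b}((1-\theta)y).$$
Integrating over $y$ proves \eqref{product}.

It remains to put these facts together. Let $m=(d-1)/2$, and for $t>0$ define $\theta\in(0,1)$
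and $w$ by
$$t=\Bigl(\frac{\theta}{1-\theta}\Bigr)^m,\qquad w=\theta^m(1-\theta)^m.$$
Then $w/\theta^{d-1}=1/t$ and $w/(1-\theta)^{d-1}=t$. By \eqref{pair} we can apply
\eqref{product} to $J_t$ and $J_{1/t}$. After multiplication by $w/t$ it reads
$$\frac wt\,\lambda(R)\le\frac{f(t)}{t^2}+f(1/t)$$
for all but finitely many $t$. The inequality is strict for small $t$, because then
$f(1/t)=\lambda(R)$, while $w/t=(1-\theta)^{d-1}<1$. We integrate from $0$ to $\infty$. By
\eqref{integral} the right side gives $2n$. On the left we use
$dt/t=m\,d\theta/(\theta(1-\theta))$ to get
$$\int_0^\infty w\,\frac{dt}t=m\int_0^1\theta^{m-1}(1-\theta)^{m-1}\,d\theta
=\frac{m\,\Gamma(m)^2}{\Gamma(2m)}=\frac{2\,\Gamma(m+1)^2}{\Gamma(2m+1)}=\frac2{c_d}.$$
Therefore $\lambda(R)<c_dn$.
\end{proof}

In particular, over any Noetherian local ring $A$ the ratio $\lambda(A/\ann M)/\lambda(M)$ is
bounded as $M$ runs over the nonzero modules of finite length. For matrices we obtain:

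\begin{cor}\label{matrices}
Over any field, the unital algebra generated by $d\ge2$ commuting $n\times n$ matrices has
dimension less than $c_dn$. For three matrices its dimension is at most $2n-1$.
\end{cor}

\begin{proof}
Extending the field $k$ does not change the dimension, so we may take $k$ algebraically closed.
The algebra is a product of local algebras $R_i$ with residue field $k$, and the maximal ideal of
each can be generated by $d$ elements. Accordingly $k^n$ is a direct sum of faithful
$R_i$-modules $M_i$. Lengths are dimensions over $k$, and we add the inequalities
$\lambda(R_i)<c_d\lambda(M_i)$.
\end{proof}

The exponential size of the constant cannot be avoided. Put
$$b_d=\binom{d-2}{\lfloor d/2\rfloor-1}.$$

\begin{prop}\label{sharp}
Let $k$ be an infinite field and $d\ge3$. Let $r_d$ be the supremum of $(\dim_kR)/n$, over all
$n$ and all unital algebras $R$ generated by $d$ commuting $n\times n$ matrices over $k$. Then
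$$c_d/2\le b_d\le r_d\le c_d.$$
\end{prop}

\begin{proof}
The last inequality is Corollary \ref{matrices}. If $d=2j+1$, then
$c_d=\binom{2j}j=2b_d$. If $d=2j+2$, then
$$\frac{c_d}{b_d}=\frac{(2j+1)\,\Gamma(j+1)^2}{\Gamma(j+\frac32)^2}
=\frac{2\,\Gamma(j+1)^2}{\Gamma(j+\frac12)\,\Gamma(j+\frac32)}\le2,$$
because $\Gamma$ is logarithmically convex. So we have only to show that $r_d\ge b_d$. This is
clear for $d=3$, where $b_d=1$.

Let $d\ge4$, and put $p=\lfloor d/2\rfloor-1$ and $q=d-2-p$. Let $A=k[u_0,\dots,u_p]$ and
$B=k[v_0,\dots,v_q]$, and let $T=\bigoplus_jA_j\otimes_kB_j$ be the coordinate ring of the Segre
variety $\mathbb P^p\times\mathbb P^q$. This variety is smooth, of dimension $d-2$ and degree
$b_d$. A general linear projection maps it finitely and birationally onto a hypersurface in
$\mathbb P^{d-1}$. Hence $d$ general elements of $T_1$ generate a subring
$T'\cong k[x_1,\dots,x_d]/(F)$, where $F$ is a form of degree $b_d$.

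For $s\ge1$ consider the graded $T$-module
$$M=\bigoplus_{i=0}^sA_i\otimes_k(B_{s-i})^*,$$
where $^*$ denotes the vector space dual, $A$ acts by multiplication, and $B$ acts by the
transpose of multiplication. Its dimension is
$$n=\sum_{i=0}^s\binom{i+p}p\binom{s-i+q}q=\binom{s+d-1}{d-1}.$$
Clearly $T_jM=0$ for $j>s$. Suppose that $j\le s$, and write a nonzero element of $T_j$ as
$g=\sum_l\alpha_l\otimes\beta_l$, with the $\alpha_l$ linearly independent and $\beta_1\ne0$.
Choose $\psi\in(B_s)^*$ which does not vanish on $\beta_1B_{s-j}$. Then
$g\cdot(1\otimes\psi)\ne0$. So the annihilator of $M$ is $T_{>s}$, and the $d$ generators of $T'$
act on $M$ by commuting matrices which generate $T'/T'_{>s}$. For large $s$ this algebra has
dimension
$$\binom{s+d}d-\binom{s+d-b_d}d,$$
and the quotient of this number by $n$ tends to $b_d$ as $s\to\infty$.
\end{proof}

When $d=4$ we have $T'=T$, and the ratio in this example is $(2s+3)/(s+3)$. The case $s=1$ is the
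familiar five-dimensional algebra of $4\times4$ matrices.

What is left open is the factor of two in Proposition \ref{sharp}. We have no examples whose
ratio exceeds $b_d$, and so we ask:

\medskip

Question: {\it Let $R$ be an Artinian local ring whose maximal ideal can be generated by $d\ge3$
elements, and let $M$ be a faithful $R$-module. Is $\lambda(R)\le b_d\,\lambda(M)$\/}?

\medskip

For $d=3$ this contains the three-matrix problem. The proof of Theorem \ref{main} gives the
constant $1$, for any $d$, when duality can take the place of \eqref{product}. Indeed, let $G$ be
any Gorenstein quotient of $R$. By \eqref{pair} we have $J_{1/t}G\subseteq(0:_GJ_t)$, and the
latter ideal has length $\lambda(G/J_tG)$. Thus $\lambda(G)\le f(t)+f(1/t)$ for all but finitely
many $t$, and \eqref{integral} gives
$$\lambda(M)=\int_1^\infty\Bigl(\frac{f(t)}{t^2}+f(1/t)\Bigr)\,dt
\ge\lambda(G)\int_1^\infty\frac{dt}{t^2}=\lambda(G).$$
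So no Gorenstein quotient of a commutative algebra of $n\times n$ matrices has dimension greater
than $n$. The case $G=R$ is classical; see \cite{Gul}. In general, however, \eqref{product} with
the best choice of $\theta$ is asymptotically an equality for powers of the maximal ideal of a
polynomial ring. This suggests that removing the last factor of two will require information
about $M$ beyond \eqref{integral} and \eqref{pair}.

\end{document}
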